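\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathfrak M}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\ff}{\mathsf f}
\newcommand{\ol}{\overline}
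\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\begin{abstract}
We prove that every countable NIP structure in a finite relational language is interpretable in an archimedean ordered field which is NIP and not real closed. Thus NIP ordered fields need not be almost real closed, and as a class they are as complicated as NIP structures in general. Likewise, every countable stable structure in such a language is interpretable in a stable field. No Diophantine conjecture is assumed. The proof rests on a local character theorem for heights in ultraproducts of function fields.
\end{abstract}

\title[On NIP Ordered Fields]{On NIP Ordered Fields and the Structures They Interpret}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Fields are considered in the language of rings and ordered fields in the language of ordered rings. Definitions and interpretations may use parameters. An ordered field is \emph{almost real closed} if it carries a henselian valuation with real closed residue field \cite{delon}.

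The model theory of NIP fields is organised around a conjecture of Shelah.

\begin{conjecture}\label{conj:shelah}
An infinite NIP field is separably closed, real closed, or admits a non-trivial henselian valuation.
\end{conjecture}

Krapp, Kuhlmann and Leh\'ericy \cite{kkl} took up its ordered version. They conjectured that strongly NIP ordered fields are almost real closed, and asked whether those which are archimedean, or dense in their real closure, are real closed. For all NIP ordered fields, the expected classification reads as follows.

\begin{conjecture}\label{conj:ordered}
Every NIP ordered field is almost real closed.
\end{conjecture}

This would reduce NIP ordered fields to ordered abelian groups. It holds in the dp-minimal case \cite{jsw}, and Johnson proved Conjecture~\ref{conj:shelah} for fields of finite dp-rank \cite{johnson}. For stable fields, Conjecture~\ref{conj:shelah} is known for large fields \cite{jtwy}, for strongly stable fields \cite{jy2} and in positive characteristic \cite{cfty}. We show that no classification of this kind exists.

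\begin{theorem}\label{thm:main}
Let $M$ be a countable structure in a finite relational language.
\begin{enumerate}
\item If $M$ is NIP, then there is a subfield $K\subseteq\R$ which is not real closed, such that $(K,<)$ is NIP and the pure field $K$ interprets $M$.
\item If $M$ is stable, then $M$ is interpretable in a stable field of characteristic $0$ which is not algebraically closed.
\end{enumerate}
\end{theorem}

We obtain $K$ by adjoining generic points to some varieties while excluding others, as Johnson and Ye do for curve-excluding fields \cite{jy1}. The difficulty is that $K$ contains a rational function field, so the rational curves on every excluded variety must be controlled. For varieties of general type, such control is the content of the geometric Lang conjecture. We prove a substitute, Theorem~\ref{thm:lc}, which suffices if the excluded varieties are chosen sparsely.

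Several ideas are borrowed. Our heights on ultraproducts are those of the globally valued fields of Ben Yaacov and Hrushovski \cite{byh}. The use of fibred powers to obtain uniformity goes back to \cite{chm,abramovich}. Our height inequality is modelled on that of Zhang \cite{zhang}, and the perturbation arguments on those of Yuan \cite{yuan}. Lemma~\ref{lem:gs} imitates the Golod--Shafarevich inequality, and Lemma~\ref{lem:simple} uses a Wronskian argument of Steinmetz \cite{steinmetz}. Proposition~\ref{prop:curve} is a statement about small points, akin to the theorem of Looper and Yap \cite{ly} on abelian varieties.

Sections~\ref{sec:prelim} and~\ref{sec:heights} contain preliminaries and the statement of Theorem~\ref{thm:lc}. Its proof occupies Sections~\ref{sec:lch}--\ref{sec:ram}. In Section~\ref{sec:soft} we derive a class of field extensions with good model theoretic properties (Theorem~\ref{thm:soft}), and in Section~\ref{sec:nip} we prove Theorem~\ref{thm:main}. Consequences and questions follow in Sections~\ref{sec:concl} and~\ref{sec:open}. Section~\ref{sec:soft} uses only the definitions of Section~\ref{sec:heights} and the statement of Theorem~\ref{thm:lc}.

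\section{General Preliminaries}\label{sec:prelim}

All fields have characteristic $0$, and $\ol F$ is the algebraic closure of $F$. Composita of abstractly given extensions are taken linearly disjoint. Passing from $L/F$ to $LF'/F'$, with $F'/F$ regular, is a \textbf{regular base change}. The \textbf{complexity} of a variety or map bounds the number and degrees of its equations. A finitely generated extension is \textbf{of general type} if it is finite or its geometric components are varieties of general type.

\begin{fact}\label{fact:gt}
\begin{enumerate}
\item If $L/F$ is of general type, so is $LF'/F'$ for any compositum. Towers of such extensions are of general type \emph{\cite{kollar}}. Being of general type is constructible in families \emph{\cite{siu}}.
\item \emph{(See \cite{ko,maehara,bjr}.)} A variety dominates only finitely many varieties of general type, each by finitely many maps. Hence, after a regular base change, every subextension of general type of $LF'/F'$ equals $L'F'$ for some $L'\subseteq L$.
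\item \emph{(See \cite[Theorem~0.1]{abramovich}.)} For a family of positive-dimensional varieties of general type and large $N$, the image of the $N$-th fibred power under the $N$-pointed birational moduli map is of general type.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:covers}\emph{(See \cite[XIII]{sga}.)}
Let $k\subseteq k'$ be algebraically closed and let $X$ be a variety over $k$. A finite cover of $X_{k'}$ whose branch divisors are defined over $k$ is itself defined over $k$.
\end{fact}

A \textbf{small model} is a countable elementary submodel $\MM$ of a large fragment of the set theoretic universe, containing the objects under discussion. Its \textbf{trace} on a field $L$ is $A=\MM\cap L$. A countable set belonging to $\MM$ is contained in $\MM$. A tuple has only countably many loci over the members of a chain of subfields. Hence $A$ is linearly disjoint, over the intersection, from every member of a chain of subfields belonging to $\MM$.

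\section{Preliminaries on Heights}\label{sec:heights}

Let $\K$ be an ultraproduct of function fields of smooth projective curves over algebraically closed fields. We regard it as the function field of an internal curve $B$ over $k$, and use results on fibrations over curves by transfer. Let $\Omega$ be its external algebraic closure. Degrees of polynomials, varieties and extensions are always standard; heights and genera may be infinite.

Places $v$ of $\Omega$ are normalised so that a uniformiser $\pi$ of $\K$ has value $1$. Let $\iota_v\in\Gal(\Omega/\K)$ be the inertia generator multiplying $\pi^r$ by $e^{2\pi ir}$. A $\Q$-divisor $w$ on a finite cover of $B$ is viewed as a function of $v$, and $\int w$ is its degree divided by that of the cover. Slopes and intersection numbers are normalised in the same way. Sets of places are measured by their indicator functions. For a vector $a$ and divisors $w_i$, put
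\[h_w(a)=\int\max_i\,(w_i-v(a_i)),\qquad h=h_0 .\]
Heights of subspaces are those of their Pl\"ucker vectors, with the induced weights. Affine tuples get an extra coordinate $1$.

Let $\gamma$ be the genus of $B$ plus one, and let $\delta=d/dt$ for a function $t$ of degree at most $\gamma$. Up to a divisor of degree $O(\gamma)$, this is differentiation with respect to a uniformiser at each place.

A \textbf{scale} is a number $\mu\ge\gamma$, up to standard factors; $\mu\prec\nu$ means $\mu=o(\nu)$. The elements of height $O(\mu)$ form an algebraically closed, $\delta$-stable field $\Omega_\mu$. For $\mu\succ\gamma$, so do the elements of height $o(\mu)$; this field is $\Omega_{<\mu}$. We write $F_\mu=F\cap\Omega_\mu$ and $F_{<\mu}=F\cap\Omega_{<\mu}$. Once $\mu$ is fixed, \textbf{bounded} means $O(\mu)$, \textbf{negligible} means $o(\mu)$, and \textbf{almost all} places means all outside a negligible set.

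Let $N/E$ be a finite Galois extension with $E\subseteq\K$. Its \textbf{inertia sets} are the sets $\{v\mid \iota_v|_N=g\}$ for $g\ne1$. An \textbf{$E$-weight} is a rational combination of these, and its \textbf{size} is the number of branch places of $N$.

\begin{definition}
A subfield $E\subseteq\K$ is \textbf{closed} if it contains $\K_\gamma$, is $\delta$-stable and relatively algebraically closed, and has the following property. For every non-zero vector $a$ over $\Omega$ and all $E$-weights $w_i$ of size at most $s$, the smallest $\ol E$-subspace $W$ containing $a$ satisfies
\begin{equation}\label{eq:closed}
h_w(W)\le\dim W\cdot h_w(a)+o(h(a)+s).
\end{equation}
\end{definition}

The fields $\K_\gamma$ and $\K_{<\mu}$ are closed, and closedness is preserved by ultraproducts. We view $(\K,E)$ in a countable language with sorts for heights and divisors and all the internal operations that we use.

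\begin{theorem}\label{thm:lc}
Let $E$ be closed and $(\K,E)$ be $\aleph_1$-saturated. If $A$ is the trace of a small model on $\Omega$, then $E(A\cap\K)$ is closed.
\end{theorem}

Fix a closed $E$ and a scale $\mu\succ\gamma$. A field $F$ with $\ol E_\mu\subseteq F\subseteq\Omega_\mu$ is \textbf{semistable} if \eqref{eq:closed} holds, with negligible error, for the $F$-spans of all vectors over $\Omega_\mu$ and all bounded $E$-weights. Closedness says that each $\ol E_\mu$ is semistable and that $\ol E$ is linearly disjoint from $\Omega_\mu$ over $\ol E_\mu$.

An \textbf{$F$-expression} is built from bounded $E$-weights and divisors of elements of $F$ by rational combinations and maxima. A divisor or set is \textbf{$F$-measurable} if, for each standard $\varepsilon>0$, it is within $\varepsilon\mu$ of an $F$-expression for $\int|\cdot|$. An \textbf{$F$-lattice} is a subquotient, with respect to $F$-subspaces, of a sum $\bigoplus\OO(w_i)$ of $F$-expressions.

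An \textbf{$F$-system} on a variety $X$ is a function $\Lambda(x)=\max_i(w_i-v(f_i(x)))$, with $f_i\in F(X)$ and $F$-expressions $w_i$. Put $h_\Lambda(x)=\int\Lambda(x)$. A system is a relatively generated $\Q$-divisor on a model of $X$ over a cover of $B$. It becomes nef after adding a bounded multiple of the fibre class $\ff$. If $d=\dim X$, then $\Lambda^d$ is its degree on the generic fibre.

We use a uniform Hilbert--Samuel formula: the lattice spanned by the monomials of degree $m$ in the generators of $\Lambda$ has degree
\begin{equation}\label{eq:hs}
\Lambda^{d+1}m^{d+1}/(d+1)!+O(m^d)\mu
\end{equation}
when $\Lambda$ is birational. Indeed, the closure of $X$ is flat over the curve. By uniform regularity, the degree is a polynomial in $m$ from a standard point on, and its first $d+2$ values from that point are bounded.

\begin{lemma}\label{lem:zhang}
For $\ol E_\mu\subseteq F\subseteq\Omega_\mu$, the following are equivalent.
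\begin{enumerate}
\item $F$ is semistable.
\item For every $x$ in $\Omega_\mu$ and every generically finite $F$-system $\Lambda$ on its locus over $F$,
\begin{equation}\label{eq:zhang}
h_\Lambda(x)\ge \Lambda^{d+1}/((d+1)\Lambda^d)-o(\mu).
\end{equation}
\item In each $F$-lattice, every step of the Harder--Narasimhan filtration at which the slope drops non-negligibly is defined over $F$.
\end{enumerate}
In this case, measurable weights may be used. Tuples conjugate over $F$ have the same $h_\Lambda$ up to $o(\mu)$, and algebraic extensions of $F$ are semistable.
\end{lemma}

\begin{proof}
An expression is a difference of two maxima of linear combinations. The inequalities are continuous in the weights and unaffected by a common twist. So it suffices to consider $E$-weights. For (1)$\Rightarrow$(2), apply \eqref{eq:closed} to monomials and use \eqref{eq:hs}.

Assume (2). A step with drop $\varepsilon\mu$ is a point $a$ of a Grassmannian, with Pl\"ucker system $\Lambda$. The divisor $\Lambda-h_\Lambda(a)\ff$ is nef, and $\Lambda-(h_\Lambda(a)+\varepsilon\mu)\ff$ is pseudo-effective on every subvariety other than $\{a\}$. So \eqref{eq:zhang} forces the locus of $a$ to be $\{a\}$, which gives (3).

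Assume (3). The vector $a$ gives a quotient of degree $h_w(a)$ of the dual of $W$. It kills all steps of larger slope, but no $F$-subspace. This gives (1).

Finally, apply (2) to a conjugate of least height, and apply the resulting equality to Chow forms.
\end{proof}

\begin{lemma}\label{lem:section}
Let $F$ be semistable and algebraically closed, and let $\Lambda,\Lambda'$ be $F$-systems on the locus of $x$. If a standard multiple of $\Lambda-\Lambda'$ has a non-zero section on a normal model, with arbitrary coefficients, then $h_\Lambda(x)\ge h_{\Lambda'}(x)-o(\mu)$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is birational and that $s$ is a section of $\Lambda-\Lambda'$. Project the model generically onto a hypersurface. A partial derivative $\Delta$ of its equation lies in the conductor; let $c$ be its degree. Then $\Delta s^m$, multiplied by any monomial of degree $m$ in the generators of $\Lambda'$, lies in the lattice of forms of degree $m+c$ in those of $\Lambda$, up to a bounded twist independent of $m$. The functions with this property form an $F$-lattice, which therefore has maximal slope at least $-O(\mu)$. By Lemma~\ref{lem:zhang}(3) it has a rational sublattice of minimal slope at least $-O(\mu)$. This sublattice does not vanish at $x$. Evaluate it there and divide by $m$.
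\end{proof}

\begin{lemma}\label{lem:inertia}
Let $F_0\subseteq\K_\mu$ be $\delta$-stable and contain $k$, and let $N/F_0$ be finite Galois. The inertia sets of $N$ are approximated by expressions in elements of $N$, equivariantly under $\Gal(N/F_0)$.
\end{lemma}

\begin{proof}
Let $N$ be generated by a conjugacy class $\{z_i\}$. Then $\iota_v=g$ if and only if $v(gp-e^{2\pi iv(p)}p)>v(p)$ for all non-zero differences $p=z_i-z_j$. Indeed, if $\tau=\iota_v^{-1}g$ preserves their leading terms, then summing the orbit of $\tau z_i-z_i$ shows that $\tau z_i=z_i$.

So an inertia set is given by a condition on finitely many valuations. It lies in the support of the divisors of finitely many $f\in F_0$. Up to $O(\gamma)$, the indicator $u$ of this support is the maximum of the polar divisors of the $\delta f/f$. Outside a set of measure $O(\mu/n)$, the valuations have absolute value at most $n$ and so take finitely many values. There, any function of them is an expression in them and in $u$, which can be truncated to lie between $0$ and $u$.
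\end{proof}

\section{Local Character of Heights}\label{sec:lch}

Let $E$ be closed and let $A$ be the trace of a small model $\MM$ on $\Omega$. We write $\mu\in\MM$ if the scale $\mu$ has a representative in $\MM$.

\begin{lemma}\label{lem:low}
If $F$ is semistable and $c$ is a tuple in $\Omega_{<\mu}$, then $F(c)$ is semistable.
\end{lemma}

\begin{proof}
After a finite extension inside $F(c)$, the locus $V$ of $c$ is geometrically integral, say of dimension $d$. Let $H$ be its hyperplane system. Consider $x$ and $\Lambda$ over $F(c)$, and the locus $Z\to V$ of $(x,c)$ over $F$. The normalised height of the fibres, as in \eqref{eq:zhang}, is a system $G$ on $V$, given by Chow forms. Put $\alpha=G\cdot H^d/\deg V$. Applying \eqref{eq:zhang} to $\Lambda+nH$ on $Z$ and letting $n\to\infty$ gives $h_\Lambda(x)\ge\alpha-o(\mu)$.

It remains to show $h_G(c)\le\alpha+o(\mu)$. Twist and multiply $G$ so that it is base point free. By \eqref{eq:hs}, for large $n$ the forms of degree $n$ on $V$ vanishing on $l$ general members of $|G|$ have slope at least $-l\alpha-\mu$. So $nH+(l\alpha+O(\mu))\ff-lG$ has a section. Apply Lemma~\ref{lem:section} over $\ol F$, use $h_H(c)=o(\mu)$, and divide by $l$.
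\end{proof}

\begin{lemma}\label{lem:gs}
If $\mu\in\MM$, then $\ol E_\mu A_\mu$ is semistable.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:zhang} fails. Taking monomials of large degree, we obtain a vector $a$ with span $W$ of dimension $r$ such that $h_w(a)\le h_w(W)/r-\kappa\mu$. Here $\kappa$ is as large as we like, while the cover of $B$ over which $W$ and the weights are defined stays fixed.

Let $W$ be defined over $\ol E_\mu(\xi)$ with $\xi$ in $A_\mu$. By elementarity, $\MM$ contains vectors $a_1,a_2,\dots$ with spans $W_j$ over $\ol E_\mu(\xi)$, with the same bounds and nearly the same heights, such that $a_1\otimes\dots\otimes a_N$ spans $\bigotimes W_j$. The first $N$ of these data are defined over a cover $B'$ of normalised genus at most $c_0N\mu$, with $c_0$ independent of $\kappa$ and $N$.

Take a normal model over $B'$ of the locus of $\xi$ on which the weighted duals of the $W_j$ are vector bundles $\WW_j$. Twisting the weights, we may assume them globally generated. Let $D_j$ be the degeneracy divisor of $r$ general sections of $\WW_j$; it is reduced. Let $H$ be the hyperplane class plus a bounded multiple of $\ff$. It is base point free and big, and $cH-D_j$ is effective for a fixed $c$.

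Fix $\WW=\WW_j$ and $D=D_j$. For a vector bundle $M$, let $\rho(M)=h^0(M)-h^0(M(-D))$ be the rank of restriction to $D$. It does not decrease under twisting by a divisor having a section non-zero on each component of $D$. The adjugate matrix embeds $\WW$ in $\OO(D)^r$. The image is cut out by $r-1$ linear conditions along $D$, whose coefficients are sections of $\OO(D)$. Hence
\[h^0(M\otimes\WW)\ge r\,h^0(M(D))-(r-1)\rho(M(2D)).\]
For $U_j=\WW^{\oplus(r-1)}\oplus\WW(-D)$ this gives
\[h^0(M\otimes U_j)\ge r^2h^0(M)-(r-1)^2\bigl(\rho(M(2cH))-\rho(M)\bigr).\]
Also $\rho(M)\le h^0(M)-h^0(M(-cH))$. So for $0<q<1$, the series $\Theta(M)=\sum_mq^mh^0(M(mH))$ satisfies
\[\Theta(M\otimes U_j)\ge r^2\,\Theta(M)\bigl(1-(q^{-2c}-1)(1-q^c)\bigr).\]
Start from $M_0=\OO(2c_0N\mu\ff)$. For $q$ near $1$, we obtain
\begin{equation}\label{eq:gs}
\Theta\Bigl(M_0\otimes\bigotimes U_j\Bigr)\ge r^{2N}e^{-O(N(1-q)^2)}\mu\deg(B'/B).
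\end{equation}

The summands on the left are $M_0\otimes\bigotimes\WW_j\,(-\sum_{j\in J}D_j)$, where $|J|$ is binomially distributed with mean $N/r$. A section of such a summand, twisted by $mH$, does not vanish on the locus of $(\xi,a_1,\dots,a_N)$. So Lemma~\ref{lem:section} applies over $\ol E_\mu$. If $\kappa>2c_0+2$, it gives an $\varepsilon>0$, independent of $N$, such that $m\ge\varepsilon N$ whenever $|J|\ge(1/r-\varepsilon)N$. In any case $m\ge-O(N)$. Moreover $h^0(mH)$ is at most $\mu\deg(B'/B)$ times a standard polynomial in $m$. So the left side of \eqref{eq:gs} is at most
\[r^{2N}N^{O(1)}\bigl(q^{\varepsilon N}+e^{-2\varepsilon^2N}q^{-O(N)}\bigr)\mu\deg(B'/B).\]
This contradicts \eqref{eq:gs} for $q$ close to $1$ and $N$ large.
\end{proof}

\begin{proposition}\label{prop:F}
Let $F=\ol EA$. For every $\mu\succ\gamma$, the field $F$ is linearly disjoint from $\Omega_\mu$ over $F_\mu$, and $F_\mu$ is semistable.
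\end{proposition}

\begin{proof}
Let $\xi$ be a tuple in $A$. The field of definition of its locus over $\ol E\Omega_\mu$ is generated by a tuple $y$ in $A$. As $\ol E$ and $\Omega_\mu$ are linearly disjoint over $\ol E_\mu$, there is a smallest field $L_\mu$ between $\ol E_\mu$ and $\Omega_\mu$ with $y$ in $\ol EL_\mu$. It is finitely generated over $\ol E_\mu$.

As $\mu$ decreases, the fields $\ol EL_\mu$, where defined, form an increasing chain of finitely generated extensions of $\ol E$. Such a chain is countable, so its members belong to $\MM$ and lie in $F$. If $\mu$ is the least scale giving a member, then $\mu\in\MM$ and $L_\mu\subseteq\ol E_\mu A_\mu$. Otherwise $L_\mu$ is generated by elements of $F_{<\mu}$.

This proves linear disjointness, and shows that $F_\mu=\ol E_\mu A_\mu F_{<\mu}$. If $\mu\notin\MM$, then $A_\mu\subseteq F_{<\mu}$. Now apply Lemmas~\ref{lem:gs} and~\ref{lem:low}.
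\end{proof}

\section{Tight Divisors}\label{sec:tight}

For a closed subscheme $Z$, let $e_Z\ge0$ be its Weil function. For points or zero-cycles, $e(p,q)$ is the largest value of the Weil function of the diagonal on their pairs of points. We write $\lesssim$ for inequality up to a standard factor and a bounded divisor, both depending only on the varieties involved. A sequence of divisors $e_j\ge0$, or of sets of places, is \textbf{tight} if $\int\max_{j\le N}e_j=o(N)\mu$ as $N\to\infty$.

Let $X$ be a variety over an algebraically closed field. A reduced divisor $D$ over a larger field is \textbf{moving} if none of its components is defined over the base. Its conjugates form a family $\DD\subseteq X\times Y$, with $D=\DD_\eta$. The map $x\mapsto\DD_x$ defines the \textbf{minimal quotient} $X\dashrightarrow X_0$, from which $D$ is pulled back.

Map $Y$ to the Hilbert scheme of divisors on a smooth model of $X$, flatten over $X$, and map $X$ to the Hilbert scheme of divisors on $Y$. In this way we can choose $X_0$ and $Y$ normal and projective, with $\DD$ Cartier and containing no fibre of either projection. By Nakai's criterion, its fibres are then ample on both sides. For independent generic $\eta_j$, we write $D_j=\DD_{\eta_j}$ and $e_j=e_\DD(\cdot,\eta_j)$. Any $\dim X_0+1$ of the $D_j$ have empty intersection in $X_0$. Up to a bounded divisor on $B$, each $e_j$ is a system.

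Below, $Z\subset\DD$ denotes a closed subset containing no component of $\DD$.

\begin{lemma}\label{lem:codim}
Let $x$ in $\Omega_\mu$ be generic in $X$ over $\ol E$. Let $\DD$ and the $\eta_j$ be defined over $\ol E_\mu$, and let $w_j\ge0$ be $E$-weights, all uniformly bounded. Then $e_Z(x,\eta_j)+\min(e_j(x),w_j)$ is tight. If $x$, $X$ and $\DD$ have negligible height, then each term has negligible degree.
\end{lemma}

\begin{proof}
Project $X$ finitely onto $\PP^d$, and take general combinations of equations for the images of $Z$ and $\DD$. Each of the two summands is then $\lesssim\min(v(f_j(x)),v(g_j(x)))$. Here $f_j$ is a form of fixed degree, normalised to be primitive at each place, and $g_j$ is a form coprime to it or a local equation of $w_j$. The normalisation costs a divisor $\lesssim0$, since $\DD$ contains no fibre $X\times\{y\}$. (This condition is not needed if $\DD$ and the $\eta_j$ have negligible height.)

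By the Koszul complex, the forms of degree $m$ modulo $(f_j,g_j)$ give a globally generated sheaf of rank $O(m^{d-2})$ and degree $O(m^{d-1})\mu$. For $m\ge C\sqrt N$, the forms lying in $N$ of these ideals therefore make up a lattice of slope at least $-O(N/m)\mu$. By Lemma~\ref{lem:zhang}(3), the maximum of the $N$ minima has degree at most $mh(x)+O(N/m)\mu$. Take $m$ of order $\sqrt N$ for the first claim. Take $N=1$ and $m\to\infty$ for the second.
\end{proof}

Let $f$ be a local equation of a moving divisor on the locus of $(x,\delta x)$. We call a component \textbf{invariant} if $\delta f$ vanishes on it. The \textbf{simple places} of $D_j$, relative to $Z$, are those with $e_j(x)=1$ and $e_Z(x,\eta_j)=0$.

\begin{lemma}\label{lem:simple}
Let $x$ be a tuple in $\K_\mu$, and let $\DD$ be a family on its locus over an algebraically closed subfield of $\Omega_{<\mu}$. Let $\eta_j$ in $\Omega_{<\mu}$ be an independent indiscernible sequence of generic parameters. If the image of $x$ in $X_0$ does not lie in $\Omega_{<\mu}$, then the sets of simple places are not tight, for any $Z$.
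\end{lemma}

\begin{proof}
By ampleness, $\int e_j(x)\ge\varepsilon\mu$ for some $\varepsilon>0$. Let $d=\dim X_0$. Up to a negligible divisor, at most $d$ of the $e_j(x)$ are positive at any place.

We first bound deep contact. Choose hyperplane sections $H_j\supseteq D_j$ of $X_0$ avoiding $x$, with Weil functions $\lambda_j$. Let $x_0,\dots,x_n$ be a basis of the $\Omega_{<\mu}$-span of the coordinates of $x$. Let $V_r$ be the $k$-span of the monomials of degree at most $r$ in the coefficients of $H_1,\dots,H_N$. Choose $r$ with $\dim V_{r+1}\le2\dim V_r$, and put $U=\sum_iV_{r+1}x_i$ and $l=\dim U$. The Wronskian of $U$ has degree $lh(x_0:\dots:x_n)+o(\mu)$. As $V_rH_j(x)\subseteq U$, it vanishes to order at least $\dim V_r\cdot(\lambda_j-l)$, up to a negligible divisor. Hence
\[\int\max_{j\le N}\,(e_j(x)-l)_+=O(\mu),\]
with a constant independent of $N$.

Next pull $\DD$ back to the locus of $(x,\delta x)$ over $\Omega_{<\mu}$, adding $\delta\eta_j$ to the parameters. The pull-back is generically reduced, by generic smoothness. Enlarge $Z$ so that, outside $Z$, the function $\delta f$ is a unit on the non-invariant components and $\delta f/f$ is regular on the invariant ones. By Lemma~\ref{lem:codim} for $\K_{<\mu}$, the $e_Z(x,\eta_j)$ are tight. Since they overlap at most $d$-fold and are indiscernible, each is negligible.

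At almost all other places, contact is simple on a non-invariant component and impossible on an invariant one. So the simple places of $D_1,\dots,D_N$ have total measure at least $(\varepsilon N-O(1))\mu$, and they overlap at most $d$-fold.
\end{proof}

Let $C$ be a curve with a derivation extending $\delta$. A point $q\in C(\Omega)$ is a \textbf{leaf} if evaluation at $q$ commutes with the derivations.

\begin{lemma}\label{lem:bs}
Suppose that $C$ and the derivation have height at most $H\ge\gamma$. Let $q_1,\dots,q_N$ be distinct leaves, outside a fixed finite set, of heights at most $H_k$. Then
\[\sum_k\int\max_{j<k}e(q_j,q_k)=O\Bigl(NH+\sum H_k\Bigr),\]
with a constant depending only on the degrees.
\end{lemma}

\begin{proof}
Choose a non-constant $u$ on $C$, and put $\omega=du-(\delta u)dt$. For a leaf $q$ and $f=u-u(q)$ we have $\omega=df-\theta f\,dt$. As a function on $C\times C$, $\theta$ is regular at the generic point of the diagonal. The form $df/f$ has at most logarithmic poles along every divisorial valuation. Put $e_k=e(\cdot,q_k)$ and $G=\max_ke_k$. Then there is a nef system $\Lambda$ of height $O(H)$, independent of $N$, such that $\omega$ embeds $G-\Lambda$ in the logarithmic cotangent sheaf of a resolution of the surface.

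By the Bogomolov--Sommese theorem \cite[Corollary~6.9]{ev}, $G-\Lambda$ is not big. For large $N$ it has positive degree on the fibres, so $G^2\le2G\cdot\Lambda=O(NH+\sum H_k)$.

For effective divisors, $\max(D,D')^2+\min(D,D')^2=D^2+D'^2$ on a model where these are Cartier. So $G^2=\sum e_k^2-\sum m_k^2$, where $m_k=\min(e_k,\max_{j<k}e_j)$ is vertical. In a fibre $\sum n_i\Gamma_i$, an integral divisor $V=\sum a_i\Gamma_i$ satisfies
\[-V^2=\sum_{i<j}n_in_j(\Gamma_i\cdot\Gamma_j)\Bigl(\frac{a_i}{n_i}-\frac{a_j}{n_j}\Bigr)^2\ge\max_i\frac{a_i}{n_i}-\min_i\frac{a_i}{n_i}.\]
Compare the values of $m_k$ at $q_k$ and at a fixed point, and use $e_k^2\ge-O(H+H_k)$.
\end{proof}

We call an indiscernible sequence of zero-cycles $P_j$ \textbf{mutually tight} if
\[\sum_{j\le N}\int\max_{k\le N,\ k\ne j}e(P_j,P_k)=o(N^2)\mu .\]

\begin{lemma}\label{lem:cut}
In the setting of Lemma~\ref{lem:codim}, let the $\eta_j$ be indiscernible and the $e_j(x)$ tight. Let $C\subseteq X_0$ be the curve cut out by $d-1$ of the $D_j$, where $d=\dim X_0$. Then the cycles cut on $C$ by the later $D_j$ are mutually tight.
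\end{lemma}

\begin{proof}
Let $G$ be the sum of the $d+1$ largest of $e_1,\dots,e_N$. It is a maximum of sums of $d+1$ systems. So $G'=G+O(\mu)\ff$ is nef, with a constant independent of $N$, and its generic fibre is $\sum D_j$. Tightness and \eqref{eq:zhang} give $G'^{d+1}=o(N^{d+1})\mu$.

For a set $T$ of at most $d$ indices, $G-\sum_{j\in T}e_j$ is effective, with horizontal part $\sum_{j\notin T}D_j$, and $G'$ exceeds it by a nef class. Intersecting successively gives
\[G'^{d+1}\ge\sum_{|T|=d}\ \sum_{p\in\bigcap_TD_j}\int\max_{k\notin T}e_k(p).\]
Keep the terms in which the first $d-1$ indices of $T$ lie in the first third and all other indices lie later. Then use indiscernibility.
\end{proof}

\begin{proposition}\label{prop:curve}
Let $C$ be a reduced curve over $\K_\mu$. Let $P_j$, $j\in\Q$, be reduced zero-cycles on $C$, rational over $\K_\mu$. Suppose that they are moving, independent and indiscernible over an algebraically closed, Galois stable field of definition $k_0$ of $C$, and mutually tight. Then there is a finitely generated field $F'$ such that all sufficiently late $P_j$ are defined over $\Omega_{<\mu}F'$.
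\end{proposition}

\begin{proof}
\textbf{Step 1.} Partition the points of $P_l$ by interalgebraicity over $k_0$. We show that almost all $\iota_v$ preserve every class. Let $b,b'\in P_l$ be independent, lying on components $C_1,C_2$.

Vectors running through an independent indiscernible sequence satisfy \eqref{eq:closed}, since their span is spanned by $\dim W$ of them. So \eqref{eq:zhang} holds at $(b,b')$, over any base defined from finitely many other indices. Take $N$ indices near $j$. On $C_1$, the maximum of the corresponding $e(\cdot,P_i)$, plus a bounded multiple of $\ff$, is a nef system $G_1$. It has degree proportional to $N$, and height $o(N)\mu$ at $b$. Define $G_2$ on $C_2$ similarly, near $k$.

Let $\Lambda$ be a nef system on $C_1\times C_2$, defined without the indices $j,k,l$. Apply \eqref{eq:zhang} to $\Lambda+n(G_1+G_2)/N$, with $N\gg n\gg1$. Since $G_1$ and $G_2$ are effective, we find
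\[h_\Lambda(b,b')\ge\text{the average of }h_\Lambda(q,q')-o(\mu),\]
taken over $q\in P_j\cap C_1$ and $q'\in P_k\cap C_2$. The same argument on one curve shows that a system on $C_1$ has the same height at all points of all these cycles. Now let $c$ be the Weil function of a subscheme of a product of models. It is a sum of two systems on the factors minus a system on the product. Hence $\int c(b,b')$ is at most the average of $\int c(q,q')$, up to $o(\mu)$.

Choose $u\in\K(C)$ non-constant on each component. Take $R$ indices, including $j$ and $k$. Let $\Phi$ be the set of cross-ratio functions of $u$ formed with triples of points from the other $R-2$ cycles. Put
\[c(q,q')=\min\Bigl(e(q,q'),\ \min_{\varphi\in\Phi}e\bigl(\varphi(q),(\iota_v\varphi)(q')\bigr)\Bigr).\]
Where $\iota_vb=b'$, the value $c(b,b')$ is at least a positive constant independent of $R$. If $c(q,q')>0$, then $q$ and $\iota_v^{-1}q'$ have the same reduction under all of $\Phi$.

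For given $q$ and $v$, the latter happens for at most four indices $k$. Indeed, among five leaves of a tree rooted at $u(q)$, the median of some three lies on the path to a fourth. Summing over the pairs $(j,k)$ therefore gives $o(R^2)\mu$, by mutual tightness. For a suitable pair, the average of $\int c(q,q')$ is as small as we like. So $\iota_vb\ne b'$ for almost all $v$.

\textbf{Step 2.} A class is thus a point $y_j$ of a curve $Y$ in the Chow variety of $C$, rational over a cover of $B$ of negligible normalised genus. The curve $Y$ is determined by finitely many $y_j$, so it is also defined over such a cover. The $y_j$ are mutually tight. Work over a cover $B'$ of this kind on which finitely many given $y_j$ are sections. Divide all numbers by $\mu\deg(B'/B)$.

There is a smooth model $S$ of $Y$, mapping to the given projective model, with $3c_2-K_S^2\le C_0$. To find one, project to $\PP^1\times B'$, resolve the branch curve and the remaining cyclic quotient singularities, and blow up base points. The constant depends only on degrees and on the bound for the height of $Y$.

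We claim that for any such $C_0$ and any $\varepsilon>0$, the average $\tau$ of $K_{S/B'}\cdot y_j$ over $j\le N$ is less than $2\varepsilon$ for large $N$. Let $m_p$ be the number of these sections through a possibly infinitely near point $p$. Then $t_N=\sum_p(m_p-1)_+=o(N^2)$. For $s>0$, put
\[n(s)=\#\{p\mid m_p>sN\},\qquad g(s)=\sum_p(m_p/N-s)_+ .\]
Blow up the points with $m_p>sN$, and give the sections the coefficient $a=1/(sN)$. All multiplicities are now at most $1$, so the pair is log canonical. Langer's inequality \cite[Theorem~0.3]{langer} states, for $D=a\sum y_j$, that
\[(K+D)^2\le3\Bigl(c_2+aN(2g(B')-2)+\sum_p(am_p)^2/4\Bigr),\]
summed over the singular points of $D$. It applies if $(K+D)^2>0$, since $K+D$ is then big for small $s$; otherwise it holds trivially up to negligible terms. Expand the left side by adjunction, and use $m(m-1)-3m^2/4\ge-1$. This gives
\[(2a-a^2)N\bigl(\tau+g(s)+sn(s)\bigr)\le C_0+4n(s)+a^2t_N+o(1).\]
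If $\tau\ge2\varepsilon$, then $g(s)+\varepsilon\le sn(s)=-sg'(s)$ on $[s_1,s_0]$, for a fixed $s_0$, any $s_1>0$ and large $N$. So $s_1(g(s_1)+\varepsilon)\ge\varepsilon s_0$. But choosing $\lceil2/s\rceil$ of the sections at random shows $g(s)\le s\,t_{\lceil2/s\rceil}=o(1/s)$. This contradiction proves the claim.

Now fix $r$ such that $K_Y+y_1+\dots+y_r$ is very ample. Blow up until $y_1,\dots,y_R$ are disjoint, with $R\gg r$. By mutual tightness, a later $y_j$ then meets $y_1+\dots+y_r$ in an arbitrarily small amount. The direct image of $K_{S/B'}+y_1+\dots+y_r$ is nef, being an extension of a trivial bundle by the nef bundle of \cite{fujita}. By the claim, most $y_j$ give quotients of it of arbitrarily small degree. So the determinants formed from these quotients have arbitrarily few zeros, and the cross-ratios of these $y_j$ in the log canonical embedding have arbitrarily small height. By indiscernibility, they lie in $\Omega_{<\mu}$. Hence the late $y_j$ are rational over $\Omega_{<\mu}$ and finitely many earlier ones.
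\end{proof}

For the rest of this section and the next, assume the hypotheses of Theorem~\ref{thm:lc}, and put $F=\ol EA$. Let $X$ be the locus over $E$ of a tuple $x$ in $A\cap\K$. Let $D$ be a divisor over $E$ which is moving over $A\cap\ol E$, and let $x_0$ be the image of $x$ in its minimal quotient.

A scale $\nu$ is \textbf{admissible} for $D$ if $\ol E(x_0)=\ol E(c)$ for some $c$ in $\Omega_\nu$, and $D$ is defined over $\Omega_\nu$ in the coordinates $c$. By closedness, two generating tuples in $\Omega_\nu$ differ by a birational map over $\ol E_\nu$. By Galois descent, $c$ can be taken in $\K$.

If $x$ and $D$ have bounded height, we call $D$ \textbf{special} at $\mu$ if the following holds for some $Z$: almost all its simple places lie in the support of a bounded $E$-weight or of a bounded divisor belonging to $\MM$.

\begin{proposition}\label{prop:special}
If $D$ is special at $\mu\succ\gamma$, then it has an admissible scale $\nu\prec\mu$.
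\end{proposition}

\begin{proof}
Take a Morley sequence $(\eta_j,w_j,\mu_j)$ in a coheir over $A\cap\K$ of the type of the parameter, weight and scale. Add derivatives to $x$ until the further derivatives generate a purely transcendental extension. We treat each $E$-prime component of the pull-back of $D$ separately. It is special, and its geometric components are either all invariant or all non-invariant.

In the non-invariant case, $\delta f$ is a unit outside some $Z$, while $v(\delta f)\ge v(f)-1$. So outside the simple places we have $e_j(x)\lesssim e_Z(x,\eta_j)$. Hence Lemma~\ref{lem:codim} applies to $e_j(x)$.

In the invariant case, invariance determines the derivative of the Chow point of $\DD_x$. So $\delta$ is a rational vector field on the minimal quotient, tangent to all $D_j$. The curves cut out by $d-1$ of the $D_j$ inherit it, and their points on further $D_j$ are leaves.

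In both cases, $\eta_j$ is determined rationally by the restrictions of $D_j$ to finitely many such curves.

Suppose that $\mu\notin\MM$. Then the $\mu_j$ are strictly monotone scales, and $x$ has negligible height. In the non-invariant case, $\int e_j(x)$ is negligible by Lemma~\ref{lem:codim}, so $h(\eta_j)$ is negligible by ampleness. In the invariant case, apply Lemma~\ref{lem:bs} to a curve and $N-1$ leaves of lower scale, together with a leaf $q$ on $D_j$. Its left side is at least a positive multiple of $(N-1)h(q)-o(\mu)$, and its right side is $O(h(q))+o(\mu)$. So again $h(\eta_j)$ is negligible, and we are done.

Suppose that $\mu\in\MM$. The restrictions of the $D_j$ to each curve are mutually tight. In the non-invariant case this is Lemma~\ref{lem:cut}. In the invariant case it follows from Lemma~\ref{lem:bs}, since $\sum_j\max_{k\ne j}e(q_j,q_k)\le2\sum_k\max_{j<k}e(q_j,q_k)$ by the ultrametric inequality. By Proposition~\ref{prop:curve}, the late parameters generate a finitely generated extension of $\Omega_{<\mu}$. So they lie in $\Omega_{<\mu}(\zeta)$ for a tuple $\zeta$ in $E_\mu$. By closedness they lie in $\ol E_{<\mu}(\zeta)$.

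Return to the original $X$ and $D$, and let $\zeta$ also generate a field of definition of the family. We may write $\eta_j=\psi(\zeta,c_j)$ with $c_j$ in $\ol E_{<\mu}$, and assume the $c_j$ indiscernible. Through $\psi$, the $D_j$ become a family with parameters $c_j$ on the locus of $(\zeta,x)$ over $\ol E_{<\mu}$. Their sets of simple places are tight, by Lemma~\ref{lem:codim} and speciality. By Lemma~\ref{lem:simple}, the image $c$ of $(\zeta,x)$ in the minimal quotient of this family lies in $\Omega_{<\mu}$. Now $\ol E(c)=\ol E(x_0)$, and in the coordinates $c$ the divisor $D_j$ has negligible height.
\end{proof}

\section{Ramification}\label{sec:ram}

\begin{lemma}\label{lem:group}
Let $P\subseteq F$ be finite Galois over $F\cap\K$, with $O(\mu)$ branch places. Then its inertia sets are measurable in terms of bounded $E$-weights and elements of $A_\mu$. Almost all its branch places lie in the support of a bounded $E$-weight or of a bounded divisor in $\MM$.
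\end{lemma}

\begin{proof}
We may assume that the number of branch places is not negligible. Describe covers by homomorphisms on $\Gal(\Omega/\K)$. Then $P$ is given by $\varphi\circ(\rho,\chi)$, where $\rho\in\MM$ and $\chi$ comes from an extension of $E$. Consider all $\chi'$ coming from $E$ such that $(\rho,\chi')$ has the same image. Each gives a cover $P'$. We have
\[\varphi(\rho,\chi)=\varphi(1,\chi\chi'^{-1})\,\varphi(\rho,\chi').\]
The first factor on the right depends only on $(\chi,\chi')$, and also only on the action on $PP'$. So it factors through a common subcover. This subcover comes from $E$ and is branched only where $P$ or $P'$ is.

If some $P'$ has negligibly many branch places, we are done. Otherwise $\mu$ is the least scale that occurs, so it is attained by some $P'\in\MM$. By Riemann--Roch, this cover is generated by an element of $A_\mu$. Apply Lemma~\ref{lem:inertia}.
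\end{proof}

\begin{lemma}\label{lem:sym}
Let $y\in\Omega_\mu$ be algebraic over $F$, let $y'\ne y$ be conjugate to it over $F\cap\K$, and let $g\in\Gal(\ol F/F)$. If a set $\Sigma$ or its complement is $F_\mu$-measurable, then the measure of $\{v\in\Sigma\mid\iota_vy=y'\}$ changes negligibly on replacing $y,y'$ by $gy,gy'$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inertia}, this measure is approximated by differences of heights of $F_\mu$-systems at the tuple of conjugates of $y$. Apply Proposition~\ref{prop:F} and Lemma~\ref{lem:zhang}.
\end{proof}

Fix $z$ algebraic over $F$, and a scale $\sigma$ such that $\K(z)$ has $O(\sigma)$ branch places. Let $z$ have its minimal polynomial over $\ol E(x)$, with $x$ in $A\cap\K$. Let $D$ be the union of the moving branch divisors of $z$ on the locus $X$ of $x$ and of their conjugates over $E$. Note that $F/\ol E(x)$ is unramified along moving divisors.

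\begin{lemma}\label{lem:central}
Let $\mu\succ\sigma$ and $F(z)=F(z')$ with $z'\in\Omega_\mu$. Then almost all $\iota_v$ preserve the Galois closure of $F(z)/F$ and centralise its group. If $z'$ is algebraic over $\ol E_\mu(c)$ with $c$ in $A\cap\K_\mu$, then its moving branch divisors are special at $\mu$.
\end{lemma}

\begin{proof}
Let $N$ and $N'$ be the Galois closures of $\K(z)$ and $\K(z')$ over $\K$. Then $N'\subseteq NP$ for some finite Galois $P\subseteq F$. By Galois theory we may shrink $P$ so that it lies in $NN'$, and so has $O(\mu)$ branch places. Almost everywhere, $\iota_vz'$ lies in $F(z')$ and is determined by $\iota_v|_P$. By Lemmas~\ref{lem:group} and~\ref{lem:sym}, we get $\iota_vgz'=g\iota_vz'$ for all $g\in\Gal(\ol F/F)$ and almost all $v$. This is the first claim.

It also shows that almost all $\iota_v$ outside the branch set of $P$ fix every conjugate of $z'$ over $F$. Exclude further a bounded divisor in $\MM$, and a bounded $E$-weight containing the places where the coefficients ramify. For suitable $Z$, at any remaining simple place of a branch divisor, $\iota_v$ generates its inertia group, by Abhyankar's lemma. It then moves some conjugate of $z'$. So these places form a negligible set.
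\end{proof}

\begin{lemma}\label{lem:level}
There is a least admissible scale for $D$.
\end{lemma}

\begin{proof}
In an indiscernible sequence of conjugates of $D$ over $A$, the sets of admissible scales are monotone. So we can choose conjugates $D_i$ for which every admissible scale of $D$ is admissible. Cut out finitely many curves by the $D_i$, so that restriction to them determines the generic member of the family. Embed their normalised components log canonically, using points on further $D_i$, and use yet further such points as projective frames.

The restrictions of $D$ now give coordinates on the parameter space $Y$. The Chow point of $\DD_x$ then gives coordinates on $X_0$. The construction is birationally invariant and of standard degree. So it produces a model whose scale is at most any admissible one.
\end{proof}

\begin{proposition}\label{prop:split}
Let $\nu\succeq\sigma$ be admissible for $D$, witnessed by a tuple $c$ in $A\cap\K_\nu$. Then $F(z)=F(z')$ for some $z'$ algebraic over $\ol E_\nu(c)$.
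\end{proposition}

\begin{proof}
Let $V$ be the locus of $c$, and put $k_1=\ol E_\nu$. By Fact~\ref{fact:covers} for the generic fibre of $X\dashrightarrow V$, we can take $z'$ algebraic over $\ol E(c)$. Its branch divisors lie in $D$ or are defined over $A$. By the same fact, we can take $z'$ algebraic over $k_1(\zeta,c)$, with $\zeta$ in $A\cap E$. Choose $\zeta$ of least transcendence degree over $k_1$. Suppose that it has scale $\mu\succ\nu$, and let $Y$ be its locus over $k_1$.

Let $G$ be the Galois group of $z$ over $F$. There are finite covers $T\to Y\times V$ and $Y'\to Y$, defined over $A$, such that the Galois closure of $F(z)$ comes from a connected $G$-cover of the geometric generic fibre of $T\to Y'$. Enlarging $Y'$, choose a section $s$ of $T\to Y'$ over $A$, lying above a general point of $V(A\cap k_1)$. Mark a point of the $G$-cover above $s$. The pointed cover has no automorphisms, so it has a model over its field of moduli. Let $y$ consist of a generator of this field and the generic point of this model. Then $y$ is algebraic over $k_1(\zeta,c)$, and $z\in F(y)$.

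Exclude a bounded divisor in $\MM$. At almost all other places, the fibre of $T$ has good reduction, and neither our generic point nor $s$ meets the branch locus. By Abhyankar's lemma, the inertia elements at these two points are conjugate under the geometric fundamental group. The first acts as $\iota_v$, which preserves the cover and centralises $G$ by Lemma~\ref{lem:central}. Hence so does the second, which means that it preserves the pointed cover. So $\iota_vy=y$.

Now use the closed field $\K_{<\mu}$ in place of $E$. By Lemma~\ref{lem:sym}, almost all of these $\iota_v$ fix every conjugate of $y$ over $\Omega_{<\mu}A$. A moving branch divisor of $y$ over $\Omega_{<\mu}$ would thus have almost all its simple places in a fixed bounded set. This contradicts Lemma~\ref{lem:simple}. By Fact~\ref{fact:covers}, $y$ lies in $\Omega_{<\mu}A$. By linear disjointness, it lies in the compositum of $A$ and the algebraic closure of $k_1A_{<\mu}$.

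Over $k_1(\zeta,c)$, the branch divisors of $y$ are defined over $A$, or pulled back from $V$, or of the form $\Delta\times V$ with $\Delta$ moving. Along the last kind, $k_1A$ is unramified. So some extension of the valuation of $\Delta$ to $k_1A$ is non-trivial on $k_1A_{<\mu}$. This means that the image of $\zeta$ in the minimal quotient for $\Delta$ lies in $\Omega_{<\mu}$.

Collect these finitely many images and their conjugates into a tuple $\zeta_1$ in $A\cap E_{<\mu}$, algebraic over $k_1(\zeta)$. By Fact~\ref{fact:covers}, $y$ lies in $A\cdot\ol{k_1(\zeta_1,c)}$. This contradicts the choice of $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
We first make a remark. Suppose that $\nu$ is admissible, witnessed by $c$, but that $A$ contains no witness. Then $\nu\notin\MM$. Take a small model $\MM'\supseteq\MM$ containing $c$, and a realisation $(z^*,c^*,\nu^*)$ of a coheir of the type of $(z,c,\nu)$ over its trace. By finite satisfiability, $\nu^*\succ\nu$ and $\nu^*\notin\MM'$. So for $z^*$ and $\MM'$, the tuple $c$ is a witness for $\nu^*$ lying in the small model. The family of the moving divisor is unchanged.

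We claim that $\sigma$ is admissible. Otherwise, the least admissible scale $\nu$ satisfies $\nu\succ\sigma$. By the remark, we may assume that it is witnessed in $A$. By Proposition~\ref{prop:split} and Lemma~\ref{lem:central}, $D$ is special at $\nu$. This contradicts Proposition~\ref{prop:special}.

Let $z\in\K$ be algebraic over $F$, and take $\sigma=\gamma$. As $\Omega_\gamma\subseteq\ol E$, the claim shows that $D$ is empty. So $z\in F$ by Fact~\ref{fact:covers}. For a finite extension $A_1$ of $\Q(x)$, the field $\K\cap\ol EA_1$ is finite over $E(x)$, and so is generated by an element of $\MM$. Hence $E'=E(A\cap\K)$ is relatively algebraically closed in $\K$. It is clearly $\delta$-stable.

By Proposition~\ref{prop:F} and Lemma~\ref{lem:zhang}, it remains to show the following. If $N=E'(z)$ is Galois with branch set of scale $\sigma\succ\gamma$, then its inertia sets are $\ol F_\sigma$-measurable at the scale $\sigma$.

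Suppose first that $A$ contains a witness for $\sigma$. By Proposition~\ref{prop:split}, $N\subseteq PN_1$, where $P\subseteq F$ and $N_1$ is generated by elements of $\Omega_\sigma$ algebraic over $\ol E(x)$. As in Lemma~\ref{lem:central}, we may assume that $P$ has $O(\sigma)$ branch places. Lemmas~\ref{lem:inertia} and~\ref{lem:group} now give measurability.

Otherwise, apply this argument to the copy provided by the remark. The elements of $\MM'$ that occur have negligible height, so they can be omitted. Measurability in terms of $E$-weights and elements algebraic over $E(x,\delta x)$ depends only on the type over $A$. So it also holds for $z$.
\end{proof}

\section{Soft Extensions}\label{sec:soft}

The \textbf{core} of $L/F$ is the union of its subextensions of general type. By Fact~\ref{fact:gt}(1), it is a field, and $L$ has trivial core over it. We call $L/F$ \textbf{coreless} if its core is $F$.

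A \textbf{configuration} in a regular extension $L/F$ consists of a tuple $\xi$ and infinitely many tuples $z_j$ in $L$, of bounded complexity, such that the $F(\xi,z_j)$ are linearly disjoint proper extensions of $F(\xi)$. If $A$ is the trace of a small model, any $z$ outside $F(A)$ yields a configuration, by elementarity.

In an ultrapower we can make a configuration indiscernible of length $\omega_1$, and move finitely many terms into the base. Then $(\xi,\eta_j,z_j)$ is generic in a fixed family $Q\to X\times Y$ over a finitely generated $F_0\subseteq F$. Here the $\eta_j\in Y(F)$ are generic and independent, and $Q_\xi$ is geometrically irreducible.

\begin{lemma}\label{lem:coreless}
If $L/F$ is coreless and $A$ is the trace of a small model on $L$, then $L/F(A)$ is coreless.
\end{lemma}

\begin{proof}
Otherwise we have a configuration with fibres $Q_{\xi,\eta_j}$ of general type. Corelessness is preserved by ultrapowers, so we may assume it indiscernible. Pull $Q$ back to a general cover $Y'\to Y$ of general type, obtaining $Q'$. The variety $Q'_\xi$ is of general type, and has positive dimension by linear disjointness. The $z_j$ lift to independent generic points $q_j$ on it.

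By Fact~\ref{fact:gt}(3) and (1), for large $N$ the moduli of $(Q'_\xi,q_1,\dots,q_N)$ generate an extension of $\ol F$ of general type. As $L/F$ is coreless, they lie in $\ol F$. So $Q'_\xi$ becomes constant over a fixed finite extension of $\ol{F_0}(\xi)$, and the $q_j$ become points over $\ol F$. Thus all the $z_j$, $j\le N$, lie in one finite extension of $\ol F(\xi)$, independent of $N$. This contradicts linear disjointness.
\end{proof}

Let $\BB$ be a class of finitely generated regular extensions of bounded complexity, closed under regular base change and under ultraproducts of the underlying varieties. A \textbf{step} is a regular extension $L/F$ of one of three kinds:
\begin{itemize}
\item[(a)] for some $F'\supseteq F$, the field $LF'$ embeds over $F'$ in $\K F'$, where $F'$ is a regular extension of a closed field $E\subseteq\K$;
\item[(b)] $L/F$ is coreless;
\item[(c)] $L/F$ belongs to $\BB$.
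\end{itemize}
A \textbf{chain} is an extension $L/F$ with a linearly ordered family of subfields $L_i$ such that two conditions hold. Each $L_i$ is a step over the union $L_{<i}$ of $F$ and the earlier fields. Each element of $L\setminus F$ lies in some $L_i\setminus L_{<i}$. Let $\CC(\BB)$ be the class of chains. It is closed under regular base change.

\begin{lemma}\label{lem:chains}
The class $\CC(\BB)$ is closed under ultraproducts. If $V_n/F_n$ are geometrically integral of bounded complexity, with ultraproduct $V/F$, then $\prod F_n(V_n)$ is in $\CC(\emptyset)$ over $F(V)$.
\end{lemma}

\begin{proof}
If the $V_n$ are curves, the second claim is a step of kind (a), with $\K=\prod\ol{F_n}(V_n)$ and $F'=E=\K_\gamma$. In general, fibre $V$ in curves and use induction and regular base change.

For the first claim, it suffices to show that an ultraproduct of steps is a chain. Kind (c) follows from the second claim, and kind (b) from constructibility.

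For kind (a), consider a subextension of general type of the ultraproduct. It comes from subextensions of general type of the factors. By Fact~\ref{fact:gt}(2), after base change these descend to subfields of $\K_n$. Pluricanonical maps show that these subfields, and the identifications, have bounded complexity. So the core of the ultraproduct is a step of kind (a), and the rest is a step of kind (b).
\end{proof}

A family $U=(U_y)$ of locally closed sets, defined over $\Q$, is \textbf{hard} for $\CC(\BB)$ if $U_y(L)=U_y(F)$ for all chains $L/F$ and all $y$ in $F$. Given a set $\HH$ of families, a regular extension $L/F$ is \textbf{$\HH$-soft} if $U_y(LF')=U_y(F')$ for all $U\in\HH$, all regular $F'/F$ and all $y$ in $F'$.

Suppose that the members of $\HH$ are hard for $\CC(\emptyset)$. Then every point of $U_y$ generates an extension of general type, since it lies in the core. If $\HH$ is finite, softness of varieties of bounded complexity is preserved by ultraproducts, and so is its failure. Indeed, an ultraproduct of new points over $F_n'(V_n)$ is a new point over $F'(V)$, by Lemma~\ref{lem:chains}.

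A configuration is \textbf{of type $\HH$} if its fibres are finite, or embed birationally in members of $\HH$ after regular base changes, all of bounded complexity.

\begin{proposition}\label{prop:hard}
Let $\HH$ consist of families hard for $\CC(\BB)$. An extension which is soft for all families hard for $\CC(\BB)$ contains no configuration of type $\HH$.
\end{proposition}

\begin{proof}
Take an indiscernible one. Birational maps over $Y$ between the $Q_\xi$ have bounded degree, and $Q_\xi$ has finitely many birational automorphisms over $Y$. So the pointed object $(Q_\xi\to Y,z_1)$ has a field of moduli. Let $w$ generate its relative algebraic closure in $F_0(\xi,\eta_1,z_1)$, including $\eta_1$. The pointed object has no automorphisms, so it has a model $Q^\flat$ over $F_0(w)$. Let $z_j^\flat$ be the point corresponding to $z_j$. The fibres of $Q^\flat$ are still finite, or embeddable in members of $\HH$ after a regular base change.

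Let $S/T$ be a chain containing a copy of $(w,(z_j^\flat)_j)$ over $F_0(\eta_j\mid j<\omega_1)\subseteq T$. We claim that $w$ lies in $T$.

Otherwise, pass to the last step in which a coordinate of $w$ appears. It contains all $z_j^\flat$, by hardness. So we may assume that $S/T$ is a step. In case (a), replace it by $\K F'/F'$ with $(\K,E)$ saturated. By Theorem~\ref{thm:lc} or Lemma~\ref{lem:coreless}, or trivially in case (c), $S$ is a step over a countably generated extension of $T$ containing $w$. By hardness, this extension contains all $z_j^\flat$. So uncountably many lie in $T(s)$, for one tuple $s$.

Let $T_0\subseteq T$ be a countable field of definition of the locus of $s$, with $w$ in $T_0(s)$. One of these $(\eta_j,z_j^\flat)$ is generic in $Q^\flat$ over $T_0(s)$. Apply Fact~\ref{fact:gt}(2) over $T_0(\eta_j)$. It shows that $Q^\flat\to Y$ is birational over $T_0(s)$ to some $Q_0\to Y$ defined over $T_0$. Choose a model, over the algebraic closure of the unpointed moduli, on which the finite automorphism group acts regularly. Its twists are biregular, so the marked point becomes a point $q\in Q_0(S)$ above $\eta_1$.

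If the fibres are finite, $q$ lies in $T$. Otherwise, over a regular extension $S_1/S$, the fibre of $Q_0$ maps injectively near $q$ to a member $U_y$ of $\HH$. Take a copy $S_1'$ of $S_1$ linearly disjoint from it over $T$. The copied map is defined and injective near the generic point of the locus of $q$ over $T$. Since $SS_1'/S_1'$ is a chain, its value at $q$ lies in $S_1'$. So again $q$ lies in $T$. The pointed moduli therefore lie in $T$, which proves the claim.

By Lemma~\ref{lem:chains} and compactness, the claim already follows from finitely many equations and inequations over $\Q$. These involve $w$, some $z_2^\flat,\dots,z_N^\flat$, and parameters from $F$. After adding further inequations, they force the $z_j^\flat$ into $T$ as well. So they define a hard family. It has a point in $L$ that is not in $F$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:soft}
There is a class of regular extensions, called \textbf{soft}, with the following properties.
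\begin{enumerate}
\item For a countable set $\HH$ of families, $L/F$ is soft if and only if it is regular and $U_y(L)=U_y(F)$ for all $U\in\HH$ and $y$ in $F$. Points of these $U_y$ generate extensions of general type.
\item The class contains $F(t)/F$. It is closed under subextensions, towers, unions and ultraproducts. An extension is soft if and only if a regular base change of it is.
\item Let $V_n/F_n$ be geometrically integral of bounded complexity, with ultraproduct $V/F$. Then $F(V)/F$ is soft if and only if almost all $F_n(V_n)/F_n$ are. Moreover, $\prod F_n(V_n)$ is always soft over $F(V)$.
\item If $L/F$ is soft and $A$ is the trace of a small model on $L$, then $L/F(A)$ is soft.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct finite sets $\emptyset=\HH_0\subseteq\HH_1\subseteq\cdots$. Let $\BB_n$ be the class of finitely generated $\HH_n$-soft extensions of complexity at most $n$. All steps for $\BB_n$ are $\HH_n$-soft, so $\HH_n$ is hard for $\CC(\BB_n)$. By Proposition~\ref{prop:hard} and compactness, finitely many families hard for $\CC(\BB_n)$ exclude all configurations of type $\HH_n$ and complexity at most $n$. Add them to obtain $\HH_{n+1}$.

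Call an extension soft if it is $\HH_n$-soft for all $n$. Then (2) is immediate. The members of $\BB_n$ remain soft at all later stages, which with Lemma~\ref{lem:chains} gives (3).

A new point of $U_y$ over $LF'$ generates an extension of general type. By Fact~\ref{fact:gt}(2), it comes from a subfield of $L$. So $L$ has a new point on a variety which maps injectively to $U_y$ after a regular base change. Adding all families of such varieties to $\bigcup\HH_n$ gives (1).

Applied over $F(A)$, this also shows that a failure of (4) yields a configuration of type $\HH_n$ for some $n$. We have excluded these.
\end{proof}

\section{NIP Ordered Fields}\label{sec:nip}

For distinct $y_1,\dots,y_m$, let $\Gamma_y$ be the affine curve $z_i^2=x-y_i$, $1\le i\le m$.

\begin{lemma}\label{lem:gamma}
There is $m_0$ such that $\Gamma_y(L)=\Gamma_y(F)$ whenever $m\ge m_0$, $L/F$ is soft and $y$ lies in $F$.
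\end{lemma}

\begin{proof}
Otherwise an ultraproduct gives a soft $L/F$ and some $x\notin F$ such that $x-y$ is a square for uncountably many $y\in F$. These square roots do not lie in a countably generated extension of $F$. This contradicts Theorem~\ref{thm:soft}(4).
\end{proof}

We prove both parts of Theorem~\ref{thm:main} together. Let $C$ be the field of real algebraic numbers in the \emph{ordered case}, and $\ol\Q$ in the \emph{stable case}. In the stable case, ignore all references to orderings.

\begin{construction}
Count equality among the relations $\rho$ of $M$. Fix $m>\max(m_0,4)$ exceeding each arity by at least $2$. Take a tuple $t$ of independent transcendentals $t_{0,i}$ and $t_{\rho,i}$, for $i\le m$. Put $y^0=(t_{0,1},\dots,t_{0,m})$. For $\rho$ of arity $r$ and points $p_1,\dots,p_r$ of $\Gamma_{y^0}$, put
\[y^\rho(p)=\bigl(t_{\rho,1}+x(p_1),\dots,t_{\rho,r}+x(p_r),t_{\rho,r+1},\dots,t_{\rho,m}\bigr).\]

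Adjoin to $C(t)$ a countable set $P$ of independent generic points of $\Gamma_{y^0}$, together with a map $\pi\colon P\to M$ with infinite fibres. A \textbf{label} is a pair $(\rho,p)$ with $p\in P^r$ and $M\models\rho(\pi p)$. For each label, adjoin countably many independent generic points of $\Gamma_{y^\rho(p)}$. Call all these points \textbf{named}, and let $R$ be the resulting field.

Let $K$ be the union of a tower $K_0=R$, $K_{n+1}=K_n(V_n)$ of soft extensions, in which every variety soft over some $K_n$ is used infinitely often.

In the ordered case, choose all generic points in $\R$, and use only varieties with a smooth real point. Arrange that each of the following is dense in the relevant smooth real locus: every fibre of $\pi$, the named points of each label, and the points added for each variety.
\end{construction}

As some $K_{n+1}$ is purely transcendental over $K_n$ and relatively algebraically closed in $K$, the field $K$ is neither real closed nor algebraically closed.

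\begin{lemma}
The pure field $K$ interprets $M$.
\end{lemma}

\begin{proof}
Let $y=y^0$ and $T=C(t)$. By Lemma~\ref{lem:gamma}, $\Gamma_y(K)=\Gamma_y(R)$. Write $T=T'(y_1)$, with $y_1$ transcendental over $T'$ and the other $y_i$ in $T'$. A point over $T$ would have $x\in T'$, by Lemma~\ref{lem:gamma}, and then $x-y_1$ is not a square.

So any point first appears when a generic point of some $\Gamma_{y'}$ is adjoined. It gives a non-constant map $\Gamma_{y'}\to\Gamma_y$, which is an isomorphism since the genera are equal and at least $2$. As the automorphism group is finite, the ratios $(y_i-y_m)/(y_{m-1}-y_m)$ are interalgebraic with those of $y'$. By independence of $t$, this forces $y'=y$. In particular, the points of $\Gamma_{y^0}(K)$ lie in $C(t,P)$ and are algebraic over $\Q(y^0,P)$.

For such points $p_i$, the same argument applies to $y=y^\rho(p)$ and $T=C(t,P)$. So $\Gamma_{y^\rho(p)}(K)\ne\emptyset$ if and only if $y^\rho(p)$ comes from a label. Hence the set $x(P)$ and the pull-backs to it of all relations of $M$, including equality, are definable.
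\end{proof}

Expand $K$ by its ordering, $C$, $t$, the sort $M$, the map $\pi$ and predicates for the named points and their labels. Let $K^*$ be a $(2^{\aleph_0})^+$-saturated ultrapower along a countably incomplete ultrafilter. Let $R^\flat$ be the subfield generated by $C^*$, $t$ and all named points of $K^*$. It is a countable union of definable sets.

\begin{lemma}\label{lem:base}
The extension $K^*/R^\flat$ is soft.
\end{lemma}

\begin{proof}
Consider a subextension of general type and dimension $d$ in the function field of a product of varieties. Some $d$ of the factors already dominate it, for generic values of the others. By Fact~\ref{fact:gt}(2), it depends only on these factors.

Let $u$ be a point in $K^*$ of a member of $\HH$ over $R^\flat$, or an algebraic element. It lies in $R^*$, since $K/R$ is soft. Apply the preceding remark in each coordinate, first to the labelled points and then to $P$. We find that the coordinates of $u$ and of its parameters lie in fields generated over $C(t)$ by boundedly many named points. By Theorem~\ref{thm:soft}(3), $u$ lies in $R^\flat$.
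\end{proof}

For a substructure $F$, let $R_F$ be the field generated by $F\cap C^*$, $t$ and the named points in $F$. Call a countable substructure $F$ \textbf{good} if:
\begin{itemize}
\item $F\cap C^*$ is relatively algebraically closed in $C^*$, and the labels of its named points lie in $F$;
\item $F$ is linearly disjoint from $R^\flat$ over $R_F$;
\item $K^*/FR^\flat$ is soft.
\end{itemize}

Let $g$ be a finite tuple. Consider the points of a member of $\HH$, or the roots of a polynomial, with parameters in a definable part of $R^\flat(g)$. By Lemma~\ref{lem:base}, Theorem~\ref{thm:soft}(4) and saturation, they lie in a definable part of $R^\flat(g')$, for some finite $g'$. We call this first-order statement about $(g,g')$ a \textbf{bound}. It follows that $K^*/NR^\flat$ is soft for every elementary submodel $N$. In particular, countable elementary submodels are good.

\begin{proposition}\label{prop:qe}
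An isomorphism $\sigma\colon F\to F'$ of good substructures which is elementary on the sort $M$ is elementary.
\end{proposition}

\begin{proof}
It suffices to extend $\sigma$, with good image, to a countable elementary submodel $G\supseteq F$. First extend it on the sort $M$, by saturation. Next extend it to the constants of $G$, then to its points of $P$, and then to its labelled points. New constants and named points are generic, by linear disjointness. They can be found in the required fibres and cuts, by density and saturation. So we may assume that $R_G\subseteq F$. Then $G/F$ is soft, by Theorem~\ref{thm:soft}(2).

Let $F(a)\subseteq G$ be finitely generated, and let $V$ be the image under $\sigma$ of the locus of $a$. By countable incompleteness, $F'$ lies in a field $T=\prod K_{n_i}$. Both $V$ and $T$ are soft over $F'R^\flat$, so $V$ is soft over $T$. By Theorem~\ref{thm:soft}(3), almost all its coordinates $V_i$ are soft. Increasing the $n_i$, we may assume that $K_{n_i+1}=K_{n_i}(V_i)$. By density, we may also assume that the resulting generic point $a'$ has the required order type over $F'$. The extensions
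\[F'R^\flat(a')\subseteq T(a')\subseteq\prod K_{n_i+1}\subseteq K^*\]
are soft, by Theorem~\ref{thm:soft}(2) and (3). So $F'(a')$ is good.

Every bound true of tuples in $F(a)$ is true of their images. Indeed, a counterexample would lie in $F'(a')R^\flat$. It would involve only finitely many further constants and named points, and these can be pulled back by the first paragraph.

By saturation, we can therefore embed $G$ over $\sigma$, linearly disjointly from $F'R^\flat$ over $F'$ and preserving all bounds. The image is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N\preceq N'\preceq K^*$ have size $2^{\aleph_0}$, and let $a$ be a tuple in $N'$. Take a small model containing these objects, with traces $F$ on $N$ and $G$ on $N'$. For a countable $F'$ with $F\preceq F'\preceq N$, consider the field generated by $G$, $F'$ and the relative algebraic closure of their constants in $C^*$. It is good. Indeed, each extension in
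\[GF'R^\flat\subseteq GNR^\flat\subseteq N'R^\flat\subseteq K^*\]
is soft: the first by regular base change, and the second by Theorem~\ref{thm:soft}(4).

By Proposition~\ref{prop:qe}, the type of $a$ over $N$ is thus determined by three data:
\begin{enumerate}
\item the set $F$ and the isomorphism type of $(G,a)$ over it;
\item the type in $M^*$ of the $M$-part of $G$ over that of $N$;
\item the order type of $G$ over $N$, that is, its type in the real closure.
\end{enumerate}
There are at most $2^{\aleph_0}$ possibilities for (1). In the stable case the same holds for (2), and (3) is absent. So the theory is stable.

In the ordered case, we use that a countable theory with the independence property has $2^{2^{\aleph_0}}$ types over some model of size $2^{\aleph_0}$, all finitely satisfiable in one countable set. In a countable NIP theory, at most $2^{\aleph_0}$ types in countably many variables are finitely satisfiable in a given countable set (see \cite[Chapter~2]{simon}).

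A type over $N$ which is finitely satisfiable in a countable set is realised in an ultrapower $N'$ of $N$ over a countable index set. Every countable tuple of $N'$ has a type over $N$ which is finitely satisfiable in a countable subset of $N$. Since $M$ and real closed fields are NIP, this leaves at most $2^{\aleph_0}$ possibilities for (2) and (3). So the expansion is NIP, and hence so is $(K,<)$.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

\begin{corollary}
There is an NIP ordered field which is dense in its real closure, is not real closed, and admits no non-trivial henselian valuation. So Conjectures~\ref{conj:shelah} and~\ref{conj:ordered} are false. There is also an NIP ordered field with a convex valuation which is not henselian, such that the ordered valued field is NIP.
\end{corollary}

\begin{proof}
Take $K$ as in Theorem~\ref{thm:main}(1). Henselian valuations on ordered fields are convex, and so trivial on $K$. The natural valuation on $K^*$ is externally definable, so naming it preserves NIP \cite[Chapter~3]{simon}. Its residue field is $\R$. If it were henselian, then $K^*$ would be almost real closed, and hence so would $K$ \cite[Proposition~2.8]{delon}.
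\end{proof}

Theorem~\ref{thm:main} leaves no room for a repaired list of NIP ordered fields. For instance, there are archimedean NIP ordered fields interpreting $\ol{\mathbb F_p}$, a $p$-adically closed field, or a model of the theory of the real exponential field. Our construction gives no bound on dp-rank, and we make no claim about the conjecture of \cite{kkl} for strongly NIP ordered fields.

\section{Open Questions}\label{sec:open}

The families in Theorem~\ref{thm:soft} are found by compactness, so we have no explicit axioms for our fields.

\begin{question}
Is there a decidable NIP ordered field which is not almost real closed?
\end{question}

The geometric Lang conjecture suggests a canonical choice of soft extensions.

\begin{question}
Does the class of coreless extensions satisfy Theorem~\ref{thm:soft}?
\end{question}

\end{document}
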